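\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Large positive values in the circle problem]{Large positive values of the error term in the Gauss circle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P(x)$ be the error term in the Gauss circle problem. We prove that $P(x)=\Omega_+\left(x^{1/4}(\log x)^{\kappa}\right)$ for every $\kappa<(15-\sqrt{145})/16=0.1849\ldots$. This improves a 1967 theorem of Corr\'adi and K\'atai, in which the gain over $x^{1/4}$ is smaller than every power of $\log x$. We show that an upper bound for $P(x)$ forces simultaneous approximations to the square roots of small integers to extend, at no cost, to most integers in a much longer range. We then use an auxiliary polynomial to show that square roots cannot be so well approximable.
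\end{abstract}
\maketitle

\section{Introduction}
Let
\[
P(x):=\sum_{0\leq n\leq x}r(n)-\pi x,
\]
where $r(n)$ counts the representations of $n$ as a sum of two squares. Thus $P(x)$ is the number of lattice points in the disc of radius $\sqrt{x}$ about the origin, minus the area of the disc.

The oscillations of $P(x)$ are described by the truncated Vorono\"i formula (see \cite[Ch.~13]{ivic}). Writing $a_n:=r(n)n^{-3/4}$, we have
\begin{equation}\label{eq:voronoi}
P(x)=-\frac{x^{1/4}}{\pi}\sum_{1\leq n\leq Z}a_n\cos\left(2\pi\sqrt{nx}+\frac{\pi}{4}\right)+O_\eps\left(x^{1/2+\eps}Z^{-1/2}\right),\quad 1\leq Z\ll x.
\end{equation}
The two signs play different roles here. To make $P(x)$ large and negative it is enough to bring many of the numbers $\sqrt{nx}$ close to integers, and Dirichlet's theorem does this for arbitrary frequencies. This is the source of Hardy's bound $P(x)=\Omega_-((x\log x)^{1/4})$ \cite{hardy}. To make $P(x)$ large and positive one has to steer the phases away from the integers. That requires quantitative information about the linear independence of the numbers $\sqrt n$.

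\subsection{Main result}
In this paper we study the positive values. Corr\'adi and K\'atai \cite{ck} proved in 1967 that
\begin{equation}\label{eq:ck}
P(x)=\Omega_+\left(x^{1/4}\exp\left(c\,\frac{(\log\log x)^{1/4}}{(\log\log\log x)^{3/4}}\right)\right)
\end{equation}
for some $c>0$, and this is still the record in the literature (see \cite{lamzouri}). We replace the exponential factor by a power of $\log x$.

\begin{theorem}\label{Pthm}
Let $\kappa_0:=(15-\sqrt{145})/16=0.1849\ldots$. For every $\kappa<\kappa_0$ there are arbitrarily large $x$ such that
\[
P(x)>x^{1/4}(\log x)^{\kappa}.
\]
\end{theorem}

The theorem is unconditional. It is probably not best possible. The maximal order of $|P(x)|$ is conjectured to be $x^{1/4}(\log x)^{1/4+o(1)}$ (see \cite{sound2003,lamzouri}), and one expects both signs to occur at this size. We do not reach the exponent $\frac14$, and in Section~\ref{sec:heuristics} we identify the step responsible for the loss.

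\subsection{Proof methods}
We assume that $P(x)\leq x^{1/4}(\log x)^\kappa$ for all large $x$ and derive a contradiction in four steps. First, a convolution turns the assumption into a lower bound for a short trigonometric sum. Second, a resonance argument shows that the square roots of the integers up to some $N$ must satisfy many approximate linear relations. Third, we exploit the positivity of $r(n)$ and the exact value $\pi/4$ of the phase in \eqref{eq:voronoi} to show that most square roots in a much longer range depend on these first ones. The last step is a Diophantine theorem which says that so much dependence is impossible.

To state this theorem we need a definition. Call a finite set $A$ of positive integers \emph{$(d,\lambda)$-degenerate} if the vector $(\sqrt n)_{n\in A}$ lies within $e^{-\lambda}$, in the supremum norm, of a subspace of $\R^A$ spanned by at most $d$ vectors with entries in $\{-4,\ldots,4\}$. This property passes to subsets of $A$.

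\begin{theorem}\label{Dthm}
Fix $\delta>0$ and integers $k\geq 2/\delta$ and $g\geq1$. Let $y$ be sufficiently large, let $Q=y^k$, and let $A$ be a set of integers each of which is a product of $k$ distinct primes in $(y,2y]$. Suppose that $1\leq d_1\leq\cdots\leq d_g$ and $\lambda_1\leq\cdots\leq\lambda_g\leq Q^2$ satisfy
\begin{enumerate}[\quad (i)]
\item $d_g\leq |A|\,Q^{-\delta}$,
\item $d_i\leq\lambda_{i-1}Q^{-3\delta}$ for $2\leq i\leq g$,
\item $d_1\leq\lambda_g\,Q^{-1/2-3\delta}$.
\end{enumerate}
Then there is an $i$ for which $A$ is not $(d_i,\lambda_i)$-degenerate.
\end{theorem}

The point of Theorem~\ref{Dthm} is that the $\lambda_i$ are only polynomial in $Q$, although the field generated by the square roots may have degree exponential in a power of $Q$.

\subsection{Related work}
Hardy \cite{hardy} showed that $P(x)=\Omega_+(x^{1/4})$, and Ingham \cite{ingham} used Kronecker's theorem to prove that $P(x)/x^{1/4}$ is unbounded above. Gangadharan \cite{gang} made this quantitative, and \eqref{eq:ck} refines his argument. These quantitative results bound each linear form in square roots from below by means of its norm. That bound is doubly exponentially small in the number of primes involved, which is why $\log\log x$ appears in \eqref{eq:ck}. For separation bounds of this type see \cite{bfms,afit}. Theorem~\ref{Dthm} gives no improvement for an individual linear form. It applies only when many forms are small at once.

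The negative values are much better understood. Hardy's bound was improved by Hafner \cite{hafner}, and Soundararajan \cite{sound2003} obtained still larger values without specifying their sign. Lamzouri \cite{lamzouri} recently proved
\[
P(x)=\Omega_-\left((x\log x)^{1/4}(\log\log x)^{\frac34(2^{1/3}-1)}\right),
\]
which is conjecturally sharp. He uses the Gamma density as a one-sided kernel whose Fourier transform lies in a prescribed sector. We use this device in Section~\ref{sec:large}, with a different shape parameter and together with a discrete counterpart, the distribution of Sibuya \cite{sibuya}.

Several other ingredients are borrowed. In Section~\ref{sec:small} we use the resonance method \cite{sound2008} with a classical Riesz product as the weight. The end of Section~\ref{sec:large} is a version of Chang's lemma \cite{chang}. The proof of Theorem~\ref{Dthm} follows the usual pattern of transcendence theory (see \cite{wald}), and is close in spirit to the periodic case of Baker's method \cite{pw}. Its zero estimate is deduced from that of Masser \cite{masser} and Philippon \cite{philippon}.

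\section{Further details on proof methods}\label{sec:heuristics}
This section is informal, and we ignore factors of size $Q^{o(1)}$. Put $t=\sqrt x$ and $\lambda=\log t$. Our assumption says that
\begin{equation}\label{eq:informal}
\sum_n a_n\cos\left(2\pi t\sqrt n+\frac\pi4\right)\gtrsim-\lambda^\kappa.
\end{equation}
If $d$ of the frequencies $\sqrt n$ with $n\leq N$ are independent to precision $e^{-\lambda}$, then we can steer their phases and make the sum as small as $-dN^{-3/4}$. So at this precision all the frequencies with $n\leq N$ are spanned by about $\lambda^\kappa N^{3/4}$ of them.

Now suppose that $t\sqrt n$ is very close to an integer for all of these $n$. Then the terms with $n\leq N$ behave at $t+u$ just as they do at $u$. Near $u=0$ the sum is modeled by
\[
\int_0^\infty v^{-3/4}\cos\left(2\pi u\sqrt v+\frac\pi4\right)dv,
\]
which is a positive multiple of $|u|^{-1/2}$ for $u<0$ but vanishes for $u>0$. Hence there is no margin in \eqref{eq:informal} just to the right of $t$, and any loss of alignment among the later terms creates negative values there. We shall see that the proportion of $n\asymp Q$ for which $t\sqrt n$ is far from an integer is at most $\lambda^\kappa QN^{-5/4}$. This is small once $N$ exceeds $(\lambda^\kappa Q)^{4/5}$. Consequently most frequencies with $n\asymp Q$ are spanned by only
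\[
d(\lambda)\approx\lambda^{8\kappa/5}Q^{3/5}
\]
of them.

The pigeonhole principle shows that any $Q$ real numbers of moderate size are spanned, to precision $e^{-\lambda}$, by about $\min(\lambda,Q)$ of them. So the bound $d(\lambda)$ is abnormally small exactly when
\begin{equation}\label{eq:window}
Q^{3/(5-8\kappa)}<\lambda<Q^{1/(4\kappa)}.
\end{equation}
Theorem~\ref{Dthm} says that such behavior cannot persist while $\lambda$ grows by a factor of more than $Q^{1/2}$. We therefore get a contradiction if
\begin{equation}\label{eq:kappa}
\frac1{4\kappa}-\frac3{5-8\kappa}>\frac12.
\end{equation}
For $0<\kappa<\frac14$ this is equivalent to $16\kappa^2-30\kappa+5>0$, that is, to $\kappa<\kappa_0$.

\begin{remark}
The range \eqref{eq:window} is nonempty for every $\kappa<\frac14$. Thus the whole gap between Theorem~\ref{Pthm} and the expected exponent comes from the factor $Q^{-1/2}$ in hypothesis (iii). This factor appears because our auxiliary polynomial has to be small on one hyperplane for each typical value of a sum of $Q$ signs.
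\end{remark}

\section{Convolution formula}\label{sec:conv}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to the nearest integer. From here to the end of Section~\ref{sec:proof1} we fix $0<\kappa<\frac14$ and assume that
\begin{equation}\label{eq:hyp}
P(x)\leq x^{1/4}(\log x)^\kappa\quad\text{for all sufficiently large }x.
\end{equation}
We also fix $0<\delta\leq\frac14$. Throughout the paper $Q$ is large in terms of all fixed quantities, and implied constants may depend on those quantities. Define
\[
F(t):=\sum_{n\geq1}a_ne^{-\pi n/Q^2}\cos\left(2\pi t\sqrt n+\frac\pi4\right).
\]

\begin{lemma}\label{convlemma}
There is a constant $C$ such that $F(t)\geq-C(\log t)^\kappa$ for all $t\geq Q^2$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:voronoi} and \eqref{eq:hyp} with $x=(t+u)^2$ and $Z=t^2$. For $|u|\leq t/2$ this gives
\[
\sum_{n\leq t^2}a_n\cos\left(2\pi(t+u)\sqrt n+\frac\pi4\right)\geq-O\left((\log t)^\kappa\right).
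\]
Integrate against $Qe^{-\pi Q^2u^2}$. The left-hand side is $O(t^{1/2})$ for all real $u$, so the range of integration may be extended to $\R$ with an error $O(1)$. The $n$th term then acquires the factor $e^{-\pi n/Q^2}$. Finally, the terms of $F(t)$ with $n>t^2\geq Q^4$ contribute $O(1)$.
\end{proof}

\section{Contribution of the small frequencies}\label{sec:small}
Call a finite set $B$ of positive integers \emph{$\lambda$-independent} if
\[
\Big|\sum_{b\in B}c_b\sqrt b\Big|\geq e^{-\lambda}\quad\text{for all nonzero }(c_b)\in\{-2,\ldots,2\}^B.
\]
If $B$ is a maximal $\lambda$-independent subset of $A$, then for each $n\in A$ there are integers $c_{n,b}$ with
\begin{equation}\label{eq:span}
\Big|2\sqrt n-\sum_{b\in B}c_{n,b}\sqrt b\Big|\leq2e^{-\lambda},\qquad|c_{n,b}|\leq4.
\end{equation}
In particular $A$ is $(|B|,\lambda)$-degenerate.

Suppose that $\lambda\geq Q^{1/2}$ and that $B\subseteq[1,Q^2]$ is $\lambda$-independent. Given $0<\rho\leq1$ and $\phi\in\R$, our resonator is the nonnegative function
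\begin{equation}\label{eq:riesz}
R(t):=\prod_{b\in B}\left(1+\rho\cos(2\pi t\sqrt b+\phi)\right)=\sum_{\epsilon\in\{-1,0,1\}^B}c_\epsilon\, e(t\omega_\epsilon),
\end{equation}
where $\omega_\epsilon=\sum_b\epsilon_b\sqrt b$. If $\epsilon$ has $j$ nonzero entries then $|c_\epsilon|=(\rho/2)^j$. The frequencies $\omega_\epsilon$ lie in $[-Q^3,Q^3]$ and are $e^{-\lambda}$-separated. Hence $3^{|B|}\leq3Q^3e^\lambda$, which implies $\sum|c_\epsilon|\leq2^{|B|}\leq e^\lambda$.

Let $\langle\cdot\rangle$ denote the mean over an interval of length at least $e^{3\lambda}$. For any real $\omega$ there is at most one $\epsilon$ with $|\omega_\epsilon-\omega|<e^{-\lambda}/2$, and integrating term by term gives
\begin{equation}\label{eq:mean}
\langle R(t)e(-t\omega)\rangle=c_\epsilon\left\langle e(t(\omega_\epsilon-\omega))\right\rangle+O(e^{-\lambda}).
\end{equation}
The main term is omitted if there is no such $\epsilon$. In particular $\langle R\rangle=1+O(e^{-\lambda})$.

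\begin{lemma}\label{smalllemma}
Suppose $\lambda\geq Q^{1/2}$ and $1\leq N\leq Q$. If $B$ is a $\lambda$-independent set of squarefree integers $b\leq N$ with $r(b)>0$, then
\[
|B|\ll\lambda^\kappa N^{3/4}Q^\delta.
\]
\end{lemma}
\begin{proof}
Take $\rho=Q^{-\delta}$ and $\phi=5\pi/4$ in \eqref{eq:riesz}, and average over $[e^{3\lambda},2e^{3\lambda}]$. Lemma~\ref{convlemma} gives $\langle RF\rangle\geq-O(\lambda^\kappa)$. We now evaluate $\langle RF\rangle$ by applying \eqref{eq:mean} with $\omega=\sqrt n$. Since
\begin{equation}\label{eq:mass}
\sum_na_ne^{-\pi n/Q^2}\ll Q^{1/2},
\end{equation}
the error terms contribute $O(1)$. So do the terms with $n>Q^3$. Each $b\in B$ contributes $-\frac12\rho\,a_be^{-\pi b/Q^2}$.

Suppose next that $n\leq Q^3$ and $n\notin B$. Square roots of distinct squarefree integers are linearly independent over $\Q$, so $\omega_\epsilon-\sqrt n$ is a nonzero algebraic integer for every $\epsilon$. If $\epsilon$ has at most $1/\delta$ nonzero entries, then this number has degree $O(1)$ and conjugates of size $O(Q^{3/2})$. Its absolute value is then at least $Q^{-O(1)}$, which exceeds $e^{-\lambda}$. Hence any $\epsilon$ occurring in \eqref{eq:mean} has more than $1/\delta$ nonzero entries, and $|c_\epsilon|\leq Q^{-1}$. By \eqref{eq:mass} these $n$ contribute $O(1)$.

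It follows that $\rho\sum_{b\in B}a_b\ll\lambda^\kappa$. Since $a_b\geq N^{-3/4}$, the lemma is proved.
\end{proof}

\section{Contribution of the large frequencies}\label{sec:large}
We now show that the phases with $n\leq N$ control most of the phases far beyond $N$.

\begin{lemma}\label{rigidlemma}
Let $\gamma:=\frac52+3\delta$. For $1\leq N\leq Q$ and $t\geq Q^2$,
\[
\sum_{N<n\leq Q^2}a_n\left(\frac Nn\right)^{\gamma/2}\|t\sqrt n\|^\delta\ll(\log t)^\kappa+\sum_{n\leq N}a_n\|t\sqrt n\|^\delta.
\]
\end{lemma}
\begin{proof}
As $x\to\infty$, the angle $\frac\pi4+\gamma\arctan x$ increases to $\frac{3\pi}2+\frac{3\pi\delta}2$. Choose $x_0=x_0(\delta)\geq1$ such that
\begin{equation}\label{eq:angle}
\frac{3\pi}2+\pi\delta\leq\frac\pi4+\gamma\arctan x\leq\frac{3\pi}2+\frac{3\pi\delta}2\quad\text{for }x\geq x_0,
\end{equation}
and put $\xi:=\sqrt N/x_0$.

We evaluate $F$ at a random point. Let $U$ have the Gamma density $(2\pi\xi)^\gamma u^{\gamma-1}e^{-2\pi\xi u}/\Gamma(\gamma)$ on $u>0$. Independently, let $J$ take each value $j\geq1$ with probability $(-1)^{j-1}\binom\delta j$. With principal branches,
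\[
\E\,e(U\sqrt v)=\left(1-i\sqrt v/\xi\right)^{-\gamma}=:w(v),\qquad\E\,z^J=1-(1-z)^\delta\quad(|z|\leq1).
\]
The probability that $J=j$ is $O(j^{-1-\delta})$, so $\E\log J\ll1$. We also have $\E\,U\ll1$ and $Jt+U\geq Q^2$. Lemma~\ref{convlemma} therefore gives $\E\,F(Jt+U)\geq-O((\log t)^\kappa)$, which means that
\begin{equation}\label{eq:averaged}
\Re\sum_{n\geq1}a_ne^{-\pi n/Q^2}e^{i\pi/4}w(n)\left(1-\left(1-e(t\sqrt n)\right)^\delta\right)\geq-O\left((\log t)^\kappa\right).
\end{equation}

We claim that the part of this sum which does not involve $t$ is bounded:
\begin{equation}\label{eq:nomain}
\Re\sum_{n\geq1}a_ne^{-\pi n/Q^2}e^{i\pi/4}w(n)=O(1).
\end{equation}
Since $|w(n)|\leq(N/n)^{5/4}$, removing the factor $e^{-\pi n/Q^2}$ changes the sum by
\[
\ll N^{5/4}\sum_n\frac{r(n)}{n^2}\min\left(1,\frac n{Q^2}\right)\ll\frac{N^{5/4}\log Q}{Q^2}\ll1.
\]
The function $v^{-3/4}w(v)$ is $O(v^{-3/4})$ and has derivative $O(v^{-7/4})$, uniformly in $\xi$. Partial summation with the trivial bound $P(v)\ll v^{1/2}$ for $v\geq 1$ gives
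\begin{align*}
\sum_na_nw(n)&=\pi\int_0^\infty v^{-3/4}w(v)\,dv+O(1)\\
&=2\pi\xi^{1/2}\int_0^\infty x^{-1/2}(1-ix)^{-\gamma}\,dx+O(1)\\
&=2\pi\xi^{1/2}e^{i\pi/4}\int_0^\infty s^{-1/2}(1+s)^{-\gamma}\,ds+O(1).
\end{align*}
In the last step we rotated the contour to $x=is$. After multiplication by $e^{i\pi/4}$ the main term is purely imaginary, and \eqref{eq:nomain} follows.

Combining \eqref{eq:averaged} and \eqref{eq:nomain}, we get
\[
\sum_{n\geq1}a_ne^{-\pi n/Q^2}\Re\left(e^{i\pi/4}w(n)\left(1-e(t\sqrt n)\right)^\delta\right)\leq O\left((\log t)^\kappa\right).
\]
A term with $n\leq N$ is $O(a_n\|t\sqrt n\|^\delta)$. Suppose that $n>N$, so that $\sqrt n/\xi\geq x_0$. The number $(1-e(t\sqrt n))^\delta$ is zero or has argument in $[-\frac{\pi\delta}2,\frac{\pi\delta}2]$. By \eqref{eq:angle}, the product inside the real part is therefore zero or has argument in $[\frac{3\pi}2+\frac{\pi\delta}2,\frac{3\pi}2+2\pi\delta]$. Its real part is at least $\sin(\pi\delta/2)$ times its modulus, and so is $\gg(N/n)^{\gamma/2}\|t\sqrt n\|^\delta$. Discarding the nonnegative terms with $n>Q^2$ proves the lemma.
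\end{proof}

Next we turn this into a statement about linear relations. Fix an integer $k\geq1$, and define
\[
\mathcal N:=\{Q<n\leq2^kQ\colon r(n)>0\},\qquad d(\lambda):=\lambda^{8\kappa/5}Q^{3/5+3\delta}.
\]

\begin{lemma}\label{deglemma}
Suppose that $\lambda\geq1$ and $d(\lambda)\leq\min(\lambda,Q^{1-\delta})$. Then $\mathcal N$ becomes $(d(\lambda),\lambda)$-degenerate after the removal of $O(Q^{1-\delta})$ elements.
\end{lemma}
\begin{proof}
Write $d=d(\lambda)$, and put $X:=e^{3\lambda}$ and $N:=\lambda^{4\kappa/5}Q^{4/5+2\delta}$. The hypotheses give $\lambda\geq Q^{3/5}$ and $N^2=dQ^{1+\delta}\leq Q^2$. Let $B$ be a maximal $6\lambda$-independent subset of the squarefree integers $q\leq N$ with $r(q)>0$. By Lemma~\ref{smalllemma},
\[
|B|\ll\lambda^\kappa N^{3/4}Q^\delta=dQ^{-\delta/2}.
\]

We first find many $t$ at which all the small frequencies are aligned. Divide $(\R/\Z)^B$ into cubes of side $1/L$, where $L=\lceil Q^{2+1/\delta}\rceil$. One cube contains $(s\sqrt b)_{b\in B}$ for a set of $s\in[0,X]$ of measure at least $XL^{-|B|}$. Subtracting an element close to the infimum of this set, we see that
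\[
\meas\left\{s\in[0,X]\colon\|s\sqrt b\|\leq1/L\text{ for all }b\in B\right\}\geq\tfrac12XL^{-|B|}.
\]
Let $\mathcal T$ consist of the numbers $t=2s\geq Q^2$ with $s$ in this last set. Since $|B|\log L=o(d)$ and $d\leq\lambda$, we have
\begin{equation}\label{eq:bohr}
\mathcal T\subseteq[Q^2,2X],\qquad\meas\mathcal T\geq Xe^{-d/10}.
\end{equation}
Any $n\leq N$ with $r(n)>0$ equals $l^2q$ with $q$ squarefree and $r(q)>0$. So \eqref{eq:span} shows that for $t\in\mathcal T$,
\[
\|t\sqrt n\|\leq\sqrt N\left(4N/L+2Xe^{-6\lambda}\right)\leq Q^{-1/\delta}.
\]

For these $t$ the right-hand side in Lemma~\ref{rigidlemma} is $O(\lambda^\kappa)$. Hence
\[
\#\left\{n\in\mathcal N\colon\|t\sqrt n\|>\tfrac1{100}\right\}\ll\lambda^\kappa Q^{3/4}\left(\frac QN\right)^{\gamma/2}\leq\lambda^\kappa Q^{2+3\delta/2}N^{-5/4}=Q^{1-\delta}.
\]
Let $A$ be the set of $n\in\mathcal N$ such that $\|t\sqrt n\|\leq\frac1{100}$ on at least $99\%$ of $\mathcal T$, by measure. Markov's inequality gives $|\mathcal N\setminus A|\ll Q^{1-\delta}$.

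It remains to bound the size of a maximal $\lambda$-independent subset $B'$ of $A$. Form the resonator \eqref{eq:riesz} on $B'$ with $\rho=\frac12$ and $\phi=0$. By \eqref{eq:mean}, its integral over $[0,2X]$ is at most $4X$. By Jensen's inequality, its mean over $\mathcal T$ is at least
\[
\exp\left(|B'|\left(0.99\log1.49+0.01\log0.5\right)\right)\geq e^{|B'|/3}.
\]
Together with \eqref{eq:bohr} this yields $e^{|B'|/3}\leq4e^{d/10}$. Thus $|B'|\leq d$, and \eqref{eq:span} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{Pthm}}\label{sec:proof1}
We deduce Theorem~\ref{Pthm} from Lemma~\ref{deglemma} and Theorem~\ref{Dthm}. We may suppose that $\frac16\leq\kappa<\kappa_0$. If the theorem is false then \eqref{eq:hyp} holds.

Let $\psi(x):=(8\kappa x+3)/5$, so that $d(Q^x)=Q^{\psi(x)+3\delta}$. The function $x-\psi(x)$ is increasing and vanishes at $3/(5-8\kappa)$. Also $\psi(x)<1$ for $x<1/(4\kappa)$. By \eqref{eq:kappa} we can choose $g$ and
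\[
\frac3{5-8\kappa}<x_1<\cdots<x_g<\frac1{4\kappa}\leq\frac32
\]
with $x_g>x_1+\frac12$ and with every gap $x_i-x_{i-1}$ smaller than $x_1-\psi(x_1)$. Then $\psi(x_i)<x_{i-1}$ for $i\geq2$. Now fix $\delta$ so small that
\begin{gather*}
\psi(x_1)+3\delta<x_1,\qquad\psi(x_i)+6\delta<x_{i-1}\quad(2\leq i\leq g),\\
\psi(x_g)+5\delta<1,\qquad\psi(x_1)+\tfrac12+6\delta<x_g.
\end{gather*}
Fix $k\geq2/\delta$, let $y$ be large, and put $Q=y^k$, $\lambda_i=Q^{x_i}$ and $d_i=d(\lambda_i)$.

There are $\gg Q/(\log Q)^k$ products of $k$ distinct primes $p\equiv1\pmod4$ in $(y,2y]$, and all of them lie in $\mathcal N$. Lemma~\ref{deglemma} applies to each $\lambda_i$. After removing the $g$ exceptional sets we are left with a set $A$ of such products which is $(d_i,\lambda_i)$-degenerate for every $i$, and $|A|\gg Q/(\log Q)^k$. Our choice of $\delta$ ensures that (i), (ii) and (iii) hold. This contradicts Theorem~\ref{Dthm}. \qed

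\section{Proof of Theorem \ref{Dthm}}\label{sec:proof2}
This section does not use \eqref{eq:hyp}. Assuming that $A$ is degenerate at every level, we will construct a polynomial which vanishes on the subset sums of certain vectors $\ell_n/\sqrt n$. We begin by showing that no polynomial of moderate degree can do this.

\subsection{A zero estimate}
For $S\subseteq\C^m$, let $\mathcal H_D(S)$ be the dimension of the space of functions on $S$ given by polynomials of degree at most $D$. Let $\cl_D(S)$ be the common zero set of the polynomials of degree at most $D$ which vanish on $S$. Translation preserves degrees, so
\begin{equation}\label{eq:closure}
\cl_D(S)+\cl_D(S')\subseteq\cl_D(S+S').
\end{equation}
Every $S$ has a subset of size $\mathcal H_D(S)$ with the same closure. Hence \eqref{eq:closure} implies
\begin{equation}\label{eq:submult}
\mathcal H_D(S+S')\leq\mathcal H_D(S)\,\mathcal H_D(S').
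\end{equation}
We quote three standard results, in which $D\geq1$ is an integer.
\begin{enumerate}[\quad (a)]
\item (Masser's zero estimate; see \cite{masser}, \cite{philippon} and \cite[Thm.~5.1]{wald}.) Let $\Sigma\subseteq\C^c$ be a finite set containing $0$. If a nonzero polynomial of degree at most $D$ vanishes on the $c$-fold sumset $\Sigma+\cdots+\Sigma$, then there is a proper subspace $W$ such that the image of $\Sigma$ in $\C^c/W$ has at most $D^{\codim W}$ elements.
\item (B\'ezout's inequality; see \cite[Prop.~3.3]{philippon}.) The irreducible components $Z$ of a subset of $\C^m$ defined by equations of degree at most $D$ satisfy $\sum_Z\deg(Z)D^{\dim Z}\leq D^m$.
\item (Chardin \cite{chardin}.) An irreducible variety $Z$ of dimension $e$ satisfies $\mathcal H_D(Z)\leq\deg(Z)\binom{D+e}e$.
\end{enumerate}

\begin{lemma}\label{zerolemma}
Fix $\eps>0$, let $Q$ be large, and let $1\leq m\leq Q$. Let $(\ell_n)_{n\in A}$ be a family of vectors in $\Q^m$, indexed by a finite set of squarefree positive integers, which contains at least $Q^\eps$ disjoint bases. Then no nonzero polynomial of degree at most $Q^3$ vanishes at all subset sums of the vectors $v_n:=\ell_n/\sqrt n$.
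\end{lemma}
\begin{proof}
Put $D=\lfloor Q^3\rfloor$, $q=\lfloor Q^{\eps/2}\rfloor$ and $h=\lceil\log_2(m+1)\rceil$, where $\log_2$ is the logarithm to base $2$. Form $q$ disjoint \emph{packets} of indices, each made of $q$ bases. The \emph{cube} of a packet is the set of subset sums of its vectors $v_n$. We will show that $\cl_D$ of a sum of $(\log Q)^{O(1)}$ cubes is all of $\C^m$.

\smallskip
\emph{Step 1. For every subspace $W\subseteq\C^m$, a cube has at least $2^{q\codim W}$ distinct elements modulo $W$.}

Let $\Gamma$ be the $\Q$-span of the $v_n$ in the packet. The numbers $1/\sqrt n$ are linearly independent over $\Q$, so $\dim_\Q\Gamma=qm$. The function
\[
f(W):=\dim_\Q(\Gamma\cap W)-q\dim_\C W
\]
satisfies $f(W+W')+f(W\cap W')\geq f(W)+f(W')$. Hence there is a unique smallest subspace $W_0$ at which $f$ is maximal. It is spanned by $\Gamma\cap W_0$, so it is defined over the field generated by the $\sqrt n$. The Galois group of this field sends each $v_n$ to $\pm v_n$. It therefore preserves $\Gamma$, and by uniqueness it preserves $W_0$. Thus $W_0$ is defined over $\Q$.

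Using the independence of the $1/\sqrt n$ again, we see that a rational combination of the $v_n$ lies in $W_0$ only if each $v_n$ occurring in it does. Each basis has at most $\dim W_0$ members in $W_0$, so $f(W_0)\leq0$. It follows that for every $W$, at least $q\codim W$ of the $v_n$ are linearly independent over $\Q$ modulo $W$. Their subset sums are distinct modulo $W$.

\smallskip
\emph{Step 2. Let $\Sigma$ be the image of a cube under a linear surjection $\C^m\to\C^c$, where $c\geq1$. If $\Sigma$ is covered by irreducible varieties of dimension at most $e$ and total degree at most $\Delta$, then}
\begin{equation}\label{eq:dimbd}
e\geq\frac c{2h}-\frac{\log_2\Delta}q.
\end{equation}

Let $D'=2^q-1$. By Step 1 and (a), no nonzero polynomial of degree at most $D'$ vanishes on the $c$-fold sumset of $\Sigma$. Writing the integers $0,\ldots,c$ in binary shows that this sumset is contained in the sum of the dilates $2^i\cdot\Sigma$ with $0\leq i<h$. Dilation does not change $\mathcal H_{D'}$, so \eqref{eq:submult} gives
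\[
\mathcal H_{D'}(\Sigma)^h\geq\binom{D'+c}c\geq\left(\frac{2^q}c\right)^c\geq2^{qc/2}.
\]
On the other hand, (c) gives $\mathcal H_{D'}(\Sigma)\leq\Delta2^{qe}$. This proves \eqref{eq:dimbd}.

\smallskip
\emph{Step 3. Iteration.}

Call a pair of nonnegative integers $(L,c)$ \emph{admissible} if, for every sum $S$ of the cubes of $L$ distinct packets, $\cl_D(S)$ contains an irreducible variety of codimension at most $c$. The pair $(0,m)$ is admissible. We claim that if $(L,c)$ is admissible, then so is $(L',c')$, where
\[
L':=K(L+1),\qquad K:=\lceil4h\log(2m)\rceil,\qquad c':=\left\lfloor\frac{4hc\log_2D}q\right\rfloor,
\]
provided that $L'\leq q$.

Suppose that $S$ is a sum of cubes and that $Y\subseteq\cl_D(S)$ is irreducible of codimension $b>c'$. Take $L+1$ unused packets. Let $S'$ be the sum of the cubes of $L$ of them, and let $S''$ be the remaining cube. Choose an irreducible $Y'\subseteq\cl_D(S')$ of codimension at most $c$. By \eqref{eq:closure}, the set $\cl_D(S'+S'')$ contains $Y'+s$ for every $s\in S''$. So a translate of $S''$ is covered by the components of $\cl_D(S'+S'')$ of codimension at most $c$. By (b), these have total degree at most $D^c$.

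Let $W$ be the tangent space to $Y$ at a smooth point, and project to $\C^m/W\cong\C^b$. Linear projection does not increase degrees. By \eqref{eq:dimbd}, one of these components, say $Z$, has a projection of dimension at least
\[
\frac b{2h}-\frac{c\log_2D}q\geq\frac b{4h}.
\]
At our point of $Y$ and a generic point of $Z$, the differential of the addition map $Y\times Z\to\C^m$ then has rank at least $\dim Y+b/(4h)$. Hence the Zariski closure of $Y+Z$ is an irreducible subvariety of $\cl_D(S+S'+S'')$ of codimension at most $b(1-1/(4h))$.

Start from $Y=S=\{0\}$ and repeat this step. Since $m(1-1/(4h))^K<1$, the codimension falls to at most $c'$ within $K$ steps. Adding further cubes only enlarges the closure, because each cube contains $0$. This proves the claim.

For large $Q$ we have $c'\leq cQ^{-\eps/3}$. So $O(1)$ applications of the claim lead from $(0,m)$ to an admissible pair $(L,0)$, with $L\leq(\log Q)^{O(1)}\leq q$. The lemma follows.
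\end{proof}

\subsection{Choice of coordinates}
Assume the hypotheses of Theorem~\ref{Dthm}, and suppose that $A$ is $(d_i,\lambda_i)$-degenerate for every $i$. Note that $|A|\leq Q$, that every $n\in A$ exceeds $Q$, and that $\lambda_i\geq Q^{3\delta}$ for all $i$. Let $V_i\subseteq\R^A$ be the sum of the first $i$ of the given subspaces, so that $\dim V_i\leq gd_i$. Choose $\alpha^{(i)}\in V_i$ within $e^{-\lambda_i}$ of $(\sqrt n)_{n\in A}$.

Pick a nonempty subset $A'\subseteq A$ which maximizes the ratio $\theta$ of $|A'|$ to the dimension of the restriction of $V_g$ to $A'$. This dimension is never zero, since all the entries of $\alpha^{(g)}$ are nonzero. By (i) we have $\theta\geq Q^\delta/g$. We will not need (i) again, so we replace $A$ by $A'$ and restrict all vectors and subspaces accordingly.

From the given spanning vectors choose a basis $b_1,\ldots,b_m$ of $V_g$, by first choosing a basis of $V_1$, then extending it to $V_2$, and so on. The indices added at the $i$th stage form the $i$th \emph{block}. It has $m_i\leq d_i$ elements, and $m_1\geq1$. Let $\ell_n\in\{-4,\ldots,4\}^m$ be the vector of $n$th entries of $b_1,\ldots,b_m$.

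We have $|A|=\theta m$, and by maximality any subfamily of the $\ell_n$ of rank $j$ has at most $\theta j$ members. Edmonds' theorem \cite{edmonds} states that a family of rank $m$ contains $p$ disjoint bases if every subfamily of rank $j$ omits at least $p(m-j)$ members, for all $j$. So the $\ell_n$ contain $\lfloor\theta\rfloor\geq Q^{\delta/2}$ disjoint bases.

Write $\alpha^{(g)}=\sum_\nu c_\nu b_\nu$. For $i\geq2$, the vector $\alpha^{(i)}-\alpha^{(i-1)}$ lies in $V_i$ and has entries at most $2e^{-\lambda_{i-1}}$. By Cramer's rule and (ii), its coordinates in our basis are at most $\exp(O(d_i\log Q)-\lambda_{i-1})\leq e^{-\lambda_{i-1}/2}$. Summing these differences gives
\begin{equation}\label{eq:cnu}
|c_\nu|\leq ge^{-\lambda_{i-1}/2}\quad\text{for $\nu$ in the $i$th block, }i\geq2.
\end{equation}
The entries of $\alpha^{(g)}$ exceed $1$, so $\max|c_\nu|\geq1/(4m)$. By \eqref{eq:cnu} the maximum is attained in the first block, and we may assume that it is attained at $\nu=1$.

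\subsection{The auxiliary polynomial}
Set
\[
D:=\lfloor\lambda_gQ^{-2\delta}\rfloor,\qquad H:=\exp(DQ^\delta),\qquad E_i:=\left\lceil\frac{100\log H}{\lambda_{i-1}}\right\rceil\quad(2\leq i\leq g).
\]
Any factor of the form $Q^{O(D)}$ is $H^{o(1)}$. We write $\|\cdot\|_1$ for the sum of the absolute values of the coefficients of a polynomial. Given a polynomial $\Phi(X_1,\ldots,X_m)$ and an integer $s$, define
\[
\Phi_s(X_2,\ldots,X_m):=\Phi(L_s,X_2,\ldots,X_m),\qquad L_s:=\frac1{c_1}\Big(s-\sum_{\nu\geq2}c_\nu X_\nu\Big).
\]
This is the restriction of $\Phi$ to the hyperplane $\sum c_\nu X_\nu=s$.

\begin{lemma}\label{auxlemma}
There is a nonzero $\Phi\in\Z[X_1,\ldots,X_m]$, of degree at most $gD$ and with coefficients at most $H$ in absolute value, such that $\|\Phi_s\|_1\leq H^{-16}$ for all integers $|s|\leq2\sqrt Q$.
\end{lemma}
\begin{proof}
We look for $\Phi$ of total degree at most $D$ in each block of variables. The number of unknown coefficients is
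\[
M=\prod_{i=1}^g\binom{D+m_i}{m_i}=H^{o(1)}.
\]
For $|s|\leq2\sqrt Q$ we have $\|L_s\|_1\leq8m\sqrt Q+m\leq Q^2$. Each coefficient of $\Phi_s$ is therefore a real linear form in the unknowns, with coefficients at most $Q^{2D}$.

The polynomial $\Phi_s$ has degree at most $D$ in the remaining $m_1-1$ variables of the first block. Among the monomials with this property, call one \emph{principal} if it has degree at most $D+E_i$ in the $i$th block for every $i\geq2$. We first check that the other monomials take care of themselves. By \eqref{eq:cnu}, the part of $L_s$ belonging to the $i$th block has norm at most $e^{-\lambda_{i-1}/3}$. A monomial of degree greater than $D+E_i$ in this block can only arise by taking more than $E_i$ factors from that part when a power of $L_s$ is expanded. So if the coefficients of $\Phi$ are at most $H$, the nonprincipal monomials contribute at most
\begin{equation}\label{eq:nonprincipal}
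MH(Q^2+1)^D\sum_{i\geq2}e^{-E_i\lambda_{i-1}/3}\leq H^{-30}
\end{equation}
to $\|\Phi_s\|_1$.

The number $M'$ of principal monomials satisfies
\[
\frac{M'}M=\frac{m_1}{D+m_1}\prod_{i\geq2}\frac{\binom{D+E_i+m_i}{m_i}}{\binom{D+m_i}{m_i}}\leq\frac{d_1}D\exp\Big(\sum_{i\geq2}\frac{d_iE_i}D\Big).
\]
By (ii),
\[
\frac{d_iE_i}D\leq\frac{100\,d_iQ^\delta}{\lambda_{i-1}}+\frac{d_i}D\ll Q^{-\delta},
\]
and by (iii), $d_1/D\ll Q^{-1/2-\delta}$. So the polynomials $\Phi_s$ with $|s|\leq2\sqrt Q$ have $O(MQ^{-\delta})$ principal coefficients in all. For large $Q$ this is at most $M/20$.

There are more than $H^M$ choices of $\Phi$ with integer coefficients in $[0,H]$. For all of them, each principal coefficient lies in $[-H^2/2,H^2/2]$. Divide this interval into at most $H^{20}$ pieces of length at most $H^{-17}$. By the pigeonhole principle, two choices have all their corresponding principal coefficients in the same pieces. Let $\Phi$ be their difference. By \eqref{eq:nonprincipal}, $\|\Phi_s\|_1\leq MH^{-17}+H^{-30}\leq H^{-16}$.
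\end{proof}

\subsection{Completion of the proof}
Let $I\subseteq A$, and put $x:=\sum_{n\in I}\ell_n/\sqrt n$. We will show that $\Phi(x)=0$.

Let $G$ be the Galois group of the field generated by the $\sqrt p$ with $p$ prime and $y<p\leq2y$. For $\sigma\in G$ write $\sigma(\sqrt n)=\chi_n(\sigma)\sqrt n$. The coordinates of $\sigma x$ are at most $4\sqrt Q$ in absolute value, so
\begin{equation}\label{eq:allconj}
|\Phi(\sigma x)|\leq H^{1+o(1)}\quad\text{for every }\sigma\in G.
\end{equation}
Moreover,
\begin{equation}\label{eq:level}
\sum_\nu c_\nu(\sigma x)_\nu=\sum_{n\in I}\chi_n(\sigma)\frac{\alpha^{(g)}_n}{\sqrt n}=s(\sigma)+O\left(Qe^{-\lambda_g}\right),
\end{equation}
where $s(\sigma):=\sum_{n\in I}\chi_n(\sigma)$ is an integer. The characters $\chi_n$ are distinct, so the mean of $s(\sigma)^2$ over $G$ is $|I|\leq Q$. Hence $|s(\sigma)|\leq2\sqrt Q$ for at least three quarters of all $\sigma$.

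Take such a $\sigma$. Since $\log H\leq\lambda_gQ^{-\delta}$ and $|c_1|\geq 1/(4Q)$, \eqref{eq:level} shows that the first coordinate of $\sigma x$ is within $H^{-20}$ of the value of $L_{s(\sigma)}$ at the other coordinates. The derivative $\partial\Phi/\partial X_1$ is at most $H^{1+o(1)}$ near $\sigma x$. So Lemma~\ref{auxlemma} gives
\begin{equation}\label{eq:mostconj}
|\Phi(\sigma x)|\leq H^{-15}\quad\text{for at least three quarters of all }\sigma\in G.
\end{equation}

Now let $\Pi:=\prod_{y<p\leq2y}\sqrt p$. The coordinates of $\Pi x$ are algebraic integers, and hence so is $\beta:=\Pi^{gD}\Phi(x)$. Because $y\leq Q^{\delta/2}$, we have $\Pi^{gD}=\exp(O(Dy))=H^{o(1)}$. By \eqref{eq:allconj} and \eqref{eq:mostconj},
\[
\frac1{|G|}\sum_{\sigma\in G}\log|\sigma\beta|\leq\left(\frac14-\frac{45}4+o(1)\right)\log H<0.
\]
The norm of $\beta$ is thus an integer of absolute value less than $1$, and $\beta=0$.

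We have shown that $\Phi$ vanishes at every subset sum of the vectors $\ell_n/\sqrt n$. Its degree is at most $gD\leq Q^3$, and the $\ell_n$ contain at least $Q^{\delta/2}$ disjoint bases. This contradicts Lemma~\ref{zerolemma}, and Theorem~\ref{Dthm} is proved. \qed

\end{document}
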